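\documentclass[11pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textnormal{(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PP}{\mathcal P}
\newcommand{\LP}{L\mathcal P}
\newcommand{\BS}{\overline{L\mathcal P}}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\DD}{\mathsf D}
\newcommand{\td}{\mathrm d}
\newcommand{\Tr}{\intercal}
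\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Unstable cohomology of $\GL_n(\Z)$\\ and free Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The compactly supported cohomology groups of the locally symmetric spaces of all $\GL_n(\Z)$, with trivial or with determinant coefficients, form a Hopf algebra. We determine all relations in these two Hopf algebras. In particular, the Pfaffian classes of Brown, Hu and Panzer of rank at least four generate a tensor algebra, and all primitive elements of rank at least four form a free Lie algebra. For trivial coefficients we deduce that the weight zero compactly supported cohomology of the moduli spaces of abelian varieties is a free associative algebra, and we prove a conjecture of Brown, Chan, Galatius and Payne. The main tool is the equidistribution of horospheres.
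\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\PP_n$ be the cone of positive definite symmetric $n\times n$ matrices $X$, and let $\LP_n=\PP_n/\R_{>0}$ be its link. The link carries the closed differential forms
\[
\beta^{4k+1}=\tr\big((X^{-1}\td X)^{4k+1}\big)\quad(k\geq1),
\qquad
\phi^{n}=\frac{\Pf(\td X\cdot X^{-1}\cdot\td X)}{\sqrt{\det X}}\quad(n\text{ even}).
\]
The canonical forms $\beta^{4k+1}$ are invariant under $\GL_n(\R)$, whereas the Pfaffian form $\phi^n$ of \cite{BHP} changes by the sign of the determinant.

Let $\chi$ be one of the characters $1$ and $\det$ of $\GL_n(\Z)$. Ash, Miller and Patzt \cite{AMP} showed that
\[
\HH_\chi=\bigoplus_{n\geq0}H_c^\bullet(\PP_n/\GL_n(\Z);\R_\chi)
\]
is a cocommutative Hopf algebra, defined over $\Q$ and bigraded by rank $n$ and degree. For $\chi=1$ this was found independently in \cite{BCGP}. For $\chi=\det$ only even ranks occur, and $\R_\chi$ is the orientation bundle. By Poincar\'e duality, $\HH_{\det}$ is dual to the real cohomology of the groups $\GL_{2n}(\Z)$, and the two algebras together account for the real cohomology of all $\SL_n(\Z)$.

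Certain products of the forms above, said to be of \emph{compact type}, vanish at infinity. They define linearly independent primitive elements of $\HH_\chi$, whose degree is one more than that of the form \cite{BrBord,BCGP,BHP}. We write $\epsilon$ for the class of smallest rank $\nu$, and $V$ for the span of the others:
\begin{center}
\begin{tabular}{cccl}
\toprule
$\chi$&$\nu$&$\epsilon$&basis of $V$, where $1\leq j_1<\dots<j_s=k$\\
\midrule
$1$&$1$&$[1]$&$[\beta^{4j_1+1}\wedge\dots\wedge\beta^{4j_s+1}]$ in rank $2k+1$\\
$\det$&$2$&$[\phi^2]$&$[\beta^{4j_1+1}\wedge\dots\wedge\beta^{4j_s+1}\wedge\phi^{2k+2}]$ in rank $2k+2$\\
\bottomrule
\end{tabular}
\end{center}
Brown, Hu and Panzer proved that the graded symmetric algebra on $\R\epsilon\oplus V$ embeds into $\HH_{\det}$ as a vector space \cite[Theorem~1.2]{BHP}. They knew of no non-zero bracket between these classes, and asked whether the Lie algebra which they generate is abelian. We answer this by giving a presentation of the whole of $\HH_\chi$.

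\subsection{Generators and relations}

We write $T$ for the tensor algebra, $\mathbb L$ for the free graded Lie algebra, and $[\ ,\ ]$ for the graded commutator.

\begin{thm}\label{thm:main}
Let $\chi\in\{1,\det\}$. There is a bigraded space $E\subset\HH_\chi$ of primitive elements such that multiplication induces an isomorphism of bigraded Hopf algebras
\[
T(\R\epsilon\oplus V\oplus E)\big/\big(\epsilon^2,\ [\epsilon,v]\text{ for }v\in V\big)
\ \xrightarrow{\ \sim\ }\ \HH_\chi .
\]
In particular, the classes of compact type generate the subalgebra $\bigwedge(\epsilon)\otimes T(V)$.
\end{thm}

\begin{corollary}\label{cor:lie}
The Lie algebra generated by the classes of compact type is the product $\R\epsilon\times\mathbb L(V)$. The Lie algebra of all primitive elements of $\HH_\chi$ of rank greater than $\nu$ is free on $V\oplus E\oplus[\epsilon,E]$, where $[\epsilon,\cdot\,]$ is injective on $E$. Its rational form is also free.
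\end{corollary}

The first non-zero brackets of Pfaffian classes are therefore
\[
\big[[\beta^5\wedge\phi^4],[\beta^9\wedge\phi^6]\big]
\qquad\text{and}\qquad
\big[[\beta^5\wedge\phi^4],[\beta^5\wedge\beta^9\wedge\phi^6]\big].
\]
They have rank $10$ and degrees $26$ and $31$. Table~\ref{tab:dims} compares the symmetric algebra with the subalgebra in theorem~\ref{thm:main}.

\begin{table}
\centering
\begin{tabular}{lrrrrrrrr}
\toprule
rank $2k$&2&4&6&8&10&12&14&16\\
\midrule
symmetric algebra on $\R\epsilon\oplus V$&1&1&3&7&15&33&73&161\\
$\bigwedge(\epsilon)\otimes T(V)$&1&1&3&7&17&41&99&239\\
\bottomrule
\end{tabular}
\caption{Dimensions for $\chi=\det$. Since $V$ has dimension $2^{k-2}$ in rank $2k\geq4$, the last row equals $\frac12\big((1+\sqrt2)^{k-1}+(1-\sqrt2)^{k-1}\big)$.}
\label{tab:dims}
\end{table}

Let $\mathcal A_g$ be the moduli space of principally polarised abelian varieties. Brown, Chan, Galatius and Payne constructed a Hopf algebra structure on $\bigoplus_gW_0H_c^\bullet(\mathcal A_g)$. They conjectured that $T(V)$, for $\chi=1$, injects into it over $\R$ \cite[\S1.6]{BCGP}.

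\begin{corollary}\label{cor:Ag}
The algebra $\bigoplus_gW_0H_c^\bullet(\mathcal A_g;\Q)$ is a free associative algebra. Over $\R$, a basis of $V$ extends to a system of free generators. In particular, the conjecture holds.
\end{corollary}

\subsection{The remaining generators}

Let $R_n$ be the reductive Borel--Serre compactification of $\LP_n/\GL_n(\Z)$. Extend $\chi$ to a character of $\GL_n(\R)$ with values $\pm1$, and let $C_n$ be the space of forms on $\LP_n$ which transform by $\chi$ under this group. Such forms define cohomology classes on $R_n$. In the other direction, averaging over $\SL_n(\Z)\backslash\SL_n(\R)$ defines a retraction
\[
\av\colon H^\bullet(R_n;\R_\chi)\longrightarrow C_n .
\]
Theorem~\ref{thm:main} rests on the following result.

\begin{thm}\label{thm:RBS}
Every class in the kernel of $\av$ is represented by a form with compact support in $\LP_n/\GL_n(\Z)$.
\end{thm}

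The rank $n$ part $E_n$ of $E$ is isomorphic to this kernel, with degrees raised by one. We do not compute it in general, but we determine where it starts and its Euler characteristic.

\begin{thm}\label{thm:E}
We have $E_n=0$ for $n\leq11$. Put $\Phi_1=1+q+q^2$ and $\Phi_{\det}=1+q^2$. Then
\[
\sum_{n,i}(-1)^i\dim E_n^i\;q^n=-\frac{q^{12}\,\Phi_\chi}{1-q^{12}}.
\]
\end{thm}

Thus the classes of compact type generate $\HH_\chi$ up to rank $11$, but not in rank $12$. The space $E$ is infinite-dimensional, and $\epsilon$ is not central in $\HH_\chi$.

\subsection{Comments}

For $\chi=1$, it was shown in \cite{BCGP} that $[\beta^5],\dots,[\beta^{45}]$ generate a free Lie algebra. Brown, Panzer and Portner \cite{BPP}, and independently Patzt and Willwacher \cite{PW}, extended this to all $[\beta^{4k+1}]$. These results concern one of the $2^{k-1}$ generators of $V$ in rank $2k+1$, and their proofs pass through the even graph complex. The analogous graph integrals vanish for the Pfaffian forms in $V$ \cite[\S1.3]{BHP}. We use no graphs, and we prove nothing about the odd graph complex.

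On the automorphic side, Franke \cite{Franke08} described the summand of the cohomology with trivial cuspidal support by a complex built from invariant forms on Levi subgroups. The complex in \S\ref{sec:inv} is of this kind, and the dimensions in the last row of table~\ref{tab:dims} are implicit in his work. The restriction on cuspidal supports in small rank which we use in \S\ref{sec:small} appears in work of Grbac and Grobner \cite{GG}. Deng \cite{Deng} uses both in his proof of the Church--Farb--Putman vanishing conjecture. We therefore do not claim the resulting Betti numbers as new. Our contribution is theorem~\ref{thm:RBS} and the multiplicative structure, both of which cover the entire cohomology, including cuspidal classes and the Eisenstein classes built from them.

The proof of theorem~\ref{thm:main} needs no Eisenstein series. Its analytic input is exponential mixing on the space of lattices, which we apply by Margulis's thickening method. The de Rham complexes in \S\ref{sec:RBS} are variants of those of Borel \cite{Borel}, Goresky, Harder and MacPherson \cite{GHM}, and Zucker \cite{Zucker01}. The use of Stokes' theorem in \S\ref{sec:sharbly} is adapted from the argument for graphs in \cite[\S6]{BHP}.

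\section{Invariant forms at infinity}

Throughout, $\Gamma=\GL_n(\Z)$, and $g\in\GL_n(\R)$ acts by $X\mapsto gXg^\Tr$. A \emph{$\chi$-form} is a form with $\gamma^*\omega=\chi(\gamma)\omega$ for all $\gamma\in\Gamma$. Compact support is always understood modulo $\Gamma$.

\subsection{A basis}

For a finite set $J$ of positive integers let $\beta_J=\bigwedge_{j\in J}\beta^{4j+1}$. For $k\geq1$ define a form on $\LP_{\nu k}$ and an integer by
\begin{align*}
\omega_{k,J}&=\beta_J,& w(J)&=2\max J+1&&\text{if }\chi=1,\\
\omega_{k,J}&=\beta_J\wedge\phi^{2k},& w(J)&=\max J+1&&\text{if }\chi=\det,
\end{align*}
with the convention $w(\emptyset)=0$. The forms of compact type are $\omega_{1,\emptyset}$ and the $\omega_{w(J),J}$ with $J\neq\emptyset$.

\begin{lemma}\label{lem:basis}
The forms $\omega_{k,J}$ with $w(J)\leq k$ are a basis of $C_{\nu k}$, and the others vanish. If $\nu\nmid n$ then $C_n=0$. On block diagonal matrices with blocks of sizes $\nu k'$ and $\nu k''$, the form $\omega_{k'+k'',J}$ restricts to
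\begin{equation}\label{eq:block}
\sum_{J=J'\sqcup J''}\pm\,\omega_{k',J'}\otimes\omega_{k'',J''},
\end{equation}
with the shuffle signs. It restricts to zero if the block sizes are not divisible by $\nu$.
\end{lemma}

\begin{proof}
For $\chi=1$ the basis is classical, see \cite[\S2]{BHP}. Let $\chi=\det$. For odd $n$, the matrix $-1$ acts trivially and has determinant $-1$, so $C_n=0$. For even $n$, the Hodge star shows that $\dim C_n$ is the same for both characters. Multiplication by $\phi^n$ is injective on invariant forms, because $\beta^5\wedge\dots\wedge\beta^{2n-3}\wedge\phi^n\neq0$ \cite[Proposition~3.1]{BHP}. Finally, $\beta^{4j+1}$ is additive for block sums, while $\phi$ is multiplicative and is zero in odd rank \cite[Lemma~2.2]{BHP}.
\end{proof}

\subsection{Coordinates and constant terms}\label{sec:coords}

Write $X=U\diag(d_1,\dots,d_n)U^\Tr$, with $U$ in the group $N$ of upper unitriangular matrices, and put $y_a=\sqrt{d_{a+1}/d_a}$. Then $\LP_n=N\times(0,\infty)^{n-1}$. The group $\mathsf B\subset\SL_n(\R)$ of upper triangular matrices with positive diagonal is identified with $\LP_n$ by $b\mapsto bb^\Tr$. From the entries of $b^{-1}\td b$ we get the $\mathsf B$-invariant coframe
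\begin{equation}\label{eq:coframe}
\td y_a/y_a,\qquad \mu_{ij}=y_i\cdots y_{j-1}\,(U^{-1}\td U)_{ij}\quad(i<j).
\end{equation}
Let $\xi_a,\xi_{ij}$ be the dual frame. For a form $\omega$ put $|\omega|_k=\sum_{j\leq k}|\nabla^j\omega|$, using an invariant metric. The Christoffel symbols in our frame are constant. Hence, up to constant factors, $|\omega|_k$ is the maximum of the frame derivatives of order at most $k$ of the coefficients of $\omega$.

A subset $S=\{a_1<\dots<a_{r-1}\}$ of $\{1,\dots,n-1\}$ cuts $n$ into blocks of sizes $n_1,\dots,n_r$. Let $P_S$ be the group of block upper triangular matrices and $N_S$ its unipotent radical. We say that $(i,j)$ \emph{crosses} $a$ if $i\leq a<j$. Each $X$ is uniquely of the form $u(X_1\oplus\dots\oplus X_r)u^\Tr$ with $u\in N_S$. This gives
\begin{equation}\label{eq:split}
\LP_n=N_S\times Z_S\times(0,\infty)^S,\qquad Z_S=\LP_{n_1}\times\dots\times\LP_{n_r},
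\end{equation}
with last coordinates $z_{a_k}=(\det X_{k+1})^{1/(2n_{k+1})}(\det X_k)^{-1/(2n_k)}$. The $z_a$ are invariant under $P_S(\Z)$, and $z_a/y_a$ is a smooth positive function on $Z_S$.

For $t\in\R^S$, let $\varphi_t$ multiply each $z_a$ by $e^{t_a}$. These flows are generated by the $\xi_a$ with $a\in S$, and they commute with $P_S$. On $\mathsf B$ they are given by $b\mapsto bg_t$, where $g_t$ is diagonal, and the ratio of its entries in places $a+1$ and $a$ is $e^{t_a}$ for $a\in S$ and $1$ otherwise.

Let $\omega$ be an $N_S(\Z)$-invariant form on an $N_S$-stable open set. Restrict it to the slices $\{u\}\times Z_S\times(0,\infty)^S$, average over $u\in N_S(\Z)\backslash N_S$, and pull the result back along the projection which forgets $u$. We call this the \emph{constant term} $c_S\omega$. In the coframe \eqref{eq:coframe}, it deletes every monomial containing a $\mu_{ij}$ which crosses an element of $S$, and it replaces each remaining coefficient $f$ by
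\[
f_S(g)=\int_{N_S(\Z)\backslash N_S}f(ug)\,\td u .
\]
The operator $c_S$ commutes with $\td$, with $P_S(\Z)$, with $\varphi_t^*$, and with the contractions $\iota_a$ by $\xi_a$. For $S\subset S'$ we have $c_{S'}c_S=c_{S'}$.

\subsection{Compactifications}

We recall some standard facts from \cite{BS}, \cite[\S4]{Zucker82} and \cite{GHM}.

The Borel--Serre enlargement $\BS_n$ is a manifold with corners, on which $\Gamma$ acts properly with compact quotient. It is covered by the $\Gamma$-translates of the chart $N\times[0,\infty)^{n-1}$. The decomposition \eqref{eq:split} extends to an open embedding of $N_S\times Z_S\times[0,\infty)^S$. Every open face is a $\Gamma$-translate of exactly one of the faces $e_S=N_S\times Z_S\times\{0\}$. The stabiliser of $e_S$ is $P_S(\Z)$, and its closure is $N_S\times\prod_k\BS_{n_k}$.

Collapsing the factor $N_S$ in each face and dividing by $\Gamma$ gives the compact Hausdorff space $R_n$. It has one stratum $Z_S/P_S(\Z)$ for each $S$. The closure of this stratum is
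\[
R_S=R_{n_1}\times\dots\times R_{n_r},
\]
and it is the union of the strata with index $S'\supset S$. For $x\in Z_S$, a \emph{basic neighbourhood} is a set
\[
O=N_S\times B\times[0,\varepsilon)^S,
\]
where $B$ is a small ball around $x$ and $\varepsilon$ is small. The only elements of $\Gamma$ which identify points of $O$ are those of the stabiliser of $x$ in $P_S(\Z)$, a finite extension of $N_S(\Z)$. The images of these sets form a neighbourhood basis of the image of $x$ in $R_n$.

The sheaf $\R_\chi$ on $R_n$ consists of the locally constant $\chi$-equivariant functions on preimages in $\BS_n$. Its restriction to $R_S$ is the external product of the sheaves $\R_\chi$ on the factors.

\subsection{Asymptotics}

\begin{definition}
A smooth $\chi$-form on $\BS_n$ is \textbf{admissible} if, for every $S$, its pullback to $e_S$ comes from a form on $Z_S$. We denote the latter by $\res_S\omega$.
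\end{definition}

The definition applies equally over open subsets of $R_n$, and on products. The description of the closure of $e_S$ shows that $\res_S\omega$ is an admissible form on $\prod_k\BS_{n_k}$. The next lemma is a version of \cite[\S2.2]{BHP}.

\begin{lemma}\label{lem:asy}
Every $\omega\in C_n$ is admissible, and $\res_S\omega$ is its restriction to block diagonal matrices.
\end{lemma}

\begin{proof}
The form $\omega$ has constant coefficients in the coframe \eqref{eq:coframe}. Fix $a$. The monomials with no $\mu_{ij}$ crossing $a$ add up to $c_{\{a\}}\omega$, which is the pullback of the restriction of $\omega$ to block diagonal matrices. By lemma~\ref{lem:basis} this comes from $Z_{\{a\}}$, so it does not involve $\td y_a/y_a$. Every other monomial contains a factor $y_a$, so it is a multiple of $y_a$ or of $\td y_a$. Thus no monomial has a pole along any $y_a=0$, and the pullback of $\omega$ to $y_a=0$ is as claimed. Smaller faces follow by iteration, and the other charts by equivariance.
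\end{proof}

\section{Cohomology of the reductive Borel--Serre compactification}\label{sec:RBS}

\subsection{Three de Rham complexes}

Choose a smooth $\Gamma$-invariant function $\varrho\colon\BS_n\to[0,1]$ which, on each basic neighbourhood, is a positive smooth multiple of $\prod_{a\in S}z_a$. Put $\ell=1-\log\varrho$. On a basic neighbourhood, $\ell$ is comparable to $1+\sum_{a\in S}|\log z_a|$.

\begin{definition}
We define three complexes of sheaves on $R_n$.
\begin{enumerate}
\item $\mathsf A$ consists of the admissible forms.
\item $\mathsf S$ consists of the \textbf{special} forms. These are the $\chi$-forms which, on some basic neighbourhood of each point, are pulled back from $B$.
\item $\mathsf L$ consists of the forms of \textbf{logarithmic growth}. These are the smooth $\chi$-forms on the interior such that each point has a basic neighbourhood, and an exponent $M$, for which $|\omega|_k=O(\ell^M)$ there for every $k$.
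\end{enumerate}
\end{definition}

We have $\mathsf S\subset\mathsf A$. The frame fields project to vector fields on $Z_S$, so special forms satisfy the growth condition with $M=0$. Hence $\mathsf S\subset\mathsf L$. As $R_n$ is compact, every $|\omega|_k$ is bounded for a global special form $\omega$.

\begin{lemma}\label{lem:poincare}
Each of $\mathsf A$, $\mathsf S$ and $\mathsf L$ is a soft resolution of $\R_\chi$. The same holds for admissible forms on the products $R_S$.
\end{lemma}

\begin{proof}
Multiply a radial bump function on $B$ by cut-off functions of the $z_a$ which equal $1$ near zero. The result is a special function. Indeed, near a face $e_{S'}$ with $S'\subset S$, it depends only on the point of $B$ and on the $z_a$ with $a\notin S'$, and these are functions on $Z_{S'}$. So there are special partitions of unity, and all three sheaves are fine.

It remains to compute the cohomology of the stalks. We work with $N_S(\Z)$-invariant forms on a basic neighbourhood and show that the cohomology is $\R$, in degree zero. Taking the $\chi$-isotypic part for the remaining finite group then gives the lemma. For $\mathsf S$ this is the Poincar\'e lemma on $B$.

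For $\mathsf A$, use the homotopy which multiplies all $z_a$ by $s\in[0,1]$. It preserves each closed face and commutes with $N_S$, so its homotopy operator preserves admissibility. It deforms $\omega$ to the pullback of the form $\res_S\omega$ on $B$, and we conclude as before. This argument also applies to products.

For $\mathsf L$ we may assume $S\neq\emptyset$. Let $\psi_s=\varphi_{(-s,\dots,-s)}$ for $s\geq0$. If $|\omega|_k=O(\ell^M)$ for all $k$, we claim that
\begin{equation}\label{eq:contract}
\big|\psi_s^*(\omega-c_S\omega)\big|_k=O\big(e^{-s}(\ell+s)^M\big).
\end{equation}
If $(i,j)$ crosses exactly $m$ elements of $S$, then
\[
\psi_s^*\mu_{ij}=e^{-ms}\mu_{ij},\qquad
\xi_{ij}(f\circ\psi_s)=e^{-ms}(\xi_{ij}f)\circ\psi_s ,
\]
while $\td y_a/y_a$ and $\xi_a$ are invariant. This bounds all terms in which a form or a derivative with $m\geq1$ occurs. The other terms are $(f-f_S)\circ\psi_s$, where $f$ is a frame derivative of a coefficient of $\omega$. After applying $\psi_s$, the orbits $N_S(\Z)\backslash N_S$ have diameter $O(e^{-s})$. The mean value theorem now gives \eqref{eq:contract}.

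Consequently
\[
h\omega=\int_0^\infty\sum_{a\in S}\iota_a\psi_s^*(\omega-c_S\omega)\,\td s
\]
has logarithmic growth, and Cartan's formula gives $\td h+h\td=1-c_S$. The image of $c_S$ consists of the forms on $B\times(0,\varepsilon)^S$ whose derivatives, in the coordinates $\log z_a$ and normal coordinates on $B$, have polynomial growth with a common exponent. In these coordinates the domain is convex, and the radial homotopy operator raises the exponent by at most one.
\end{proof}

\begin{lemma}\label{lem:strata}
Suppose that $\mathsf F_S$ is a soft resolution of $\R_\chi|_{R_S}$ for each $S$, and that we have transitive maps $\mathsf F_S|_{R_{S'}}\to\mathsf F_{S'}$ for $S\subset S'$ which are the identity on $\R_\chi$. Give $\bigoplus_S\mathsf F_S(R_S)[-|S|]$ the differential whose component at $S=\{a_1<\dots<a_s\}$ is
\begin{equation}\label{eq:total}
(-1)^s\,\td\eta_S+\sum_{k=1}^s(-1)^{k-1}\,\eta_{S\setminus a_k}\big|_S .
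\end{equation}
This complex computes $H_c^\bullet(\LP_n/\Gamma;\R_\chi)$. Its projection to the component $S=\emptyset$ induces the natural map to $H^\bullet(R_n;\R_\chi)$.
\end{lemma}

\begin{proof}
Let $j$ be the inclusion of the open stratum. The sequence
\[
0\to j_!\R_\chi\to\R_\chi\to\bigoplus_{|S|=1}\R_\chi|_{R_S}\to\bigoplus_{|S|=2}\R_\chi|_{R_S}\to\cdots
\]
is exact. Indeed, on the stratum $S'\neq\emptyset$, its stalk is the augmented cochain complex of the simplex with vertex set $S'$, tensored with the stalk of $\R_\chi$. So the total complex of the $\mathsf F_S$ is a soft resolution of $j_!\R_\chi$.
\end{proof}

\subsection{Averaging}

The wedge pairing on $\SL_n(\R)$-invariant forms is perfect. So for an admissible form $\omega$, there is a unique $\SL_n(\R)$-invariant form $\av(\omega)$ such that
\[
\int_{\LP_n/\SL_n(\Z)}\av(\omega)\wedge\alpha=\int_{\LP_n/\SL_n(\Z)}\omega\wedge\alpha
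\]
for all $\SL_n(\R)$-invariant $\alpha$. The integrals converge by lemma~\ref{lem:asy}, applied to both characters. The construction commutes with $\Gamma$, hence $\av(\omega)\in C_n$. Moreover $\av(\td\omega)=0$ by Stokes' theorem, because on each facet $\omega\wedge\alpha$ is pulled back from a space of smaller dimension. We obtain the retraction $\av\colon H^\bullet(R_n;\R_\chi)\to C_n$.

Let $o\in\LP_n$ be the class of the identity matrix. To a special form $\omega$ and a multivector $\tau$ at $o$ we attach the function
\begin{equation}\label{eq:coeff}
f_\tau(g)=(g^*\omega)_o(\tau)\qquad\text{on }\SL_n(\Z)\backslash\SL_n(\R).
\end{equation}
The coefficients of $\omega$ in the coframe \eqref{eq:coframe} are restrictions of such functions to $\mathsf B$. Since all $|\omega|_k$ are bounded, so are all left-invariant derivatives of $f_\tau$. The form $\int g^*\omega\,\td g$, taken with the invariant probability measure, has the property which defines $\av(\omega)$. Therefore $f_\tau$ has mean value $\av(\omega)_o(\tau)$.

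\subsection{Equidistribution}

We use exponential mixing in the following form \cite[\S3]{KM99}. For $n\geq2$ there are $\kappa>0$ and an $L^2$-Sobolev norm $\|\cdot\|_{\mathrm{Sob}}$ on $\SL_n(\Z)\backslash\SL_n(\R)$ such that, for smooth $\Psi$ and $f$ with $\int f=0$,
\begin{equation}\label{eq:mixing}
\Big|\int\Psi(x)f(xg)\,\td x\Big|\leq\|g\|^{-\kappa}\,\|\Psi\|_{\mathrm{Sob}}\,\|f\|_{\mathrm{Sob}} .
\end{equation}
Here $\|g\|$ is the operator norm. The next lemma is a standard consequence, compare \cite[\S2.4]{KM96}. We include the proof because we need the dependence on $b$. Write $|t|=\sum_at_a$.

\begin{lemma}\label{lem:equi}
Let $f$ be a smooth function on $\SL_n(\Z)\backslash\SL_n(\R)$ with mean zero, which is bounded together with all its left-invariant derivatives. Let $S\neq\emptyset$. There are $c,\delta>0$ such that
\[
f_S(bg_t)=O\big(\min\{1,\ \|b\|^ce^{-\delta|t|}\}\big)
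\qquad\text{for }b\in\mathsf B,\ t\in\R_{\geq0}^S .
\]
\end{lemma}

\begin{proof}
The function $f_S$ is bounded and left $N_S$-invariant. So we may replace $b$ by its block diagonal part, which does not increase $\|b\|$. Put $g=bg_t$.

Let $P^-$ be the block lower triangular subgroup of $\SL_n(\R)$. On the open set $N_SP^-$, the Haar measure is $\td u\,\td p$ for a right Haar measure $\td p$. Fix $\psi\in C_c^\infty(N_S)$ whose left $N_S(\Z)$-translates sum to $1$. For $0<\varepsilon\leq1$, choose a bump function $\psi_\varepsilon\geq0$ of integral $1$ on $P^-$, supported in $\{\exp\zeta:\|\zeta\|\leq\varepsilon\}$, whose derivatives of each order grow at most polynomially in $1/\varepsilon$. Let $\Psi$ be the sum of the left $\SL_n(\Z)$-translates of $up\mapsto\psi(u)\psi_\varepsilon(p)$. Then $\|\Psi\|_{\mathrm{Sob}}=O(\varepsilon^{-A})$ for some $A$, and
\[
\int\Psi(x)f(xg)\,\td x=\iint\psi(u)\psi_\varepsilon(p)\,f(ug\cdot g^{-1}pg)\,\td u\,\td p .
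\]
Conjugation by $b$ preserves the Lie algebra of $P^-$, and it has norm at most $\|b\|\|b^{-1}\|\leq\|b\|^n$. The map $\zeta\mapsto g_t^{-1}\zeta g_t$ enlarges no entry of a block lower triangular matrix. Hence the right-hand side equals $f_S(g)+O(\|b\|^n\varepsilon)$.

On the other hand, $\|g\|\geq\|g_t\|/\|b^{-1}\|\geq e^{|t|/n}\|b\|^{-n}$. So \eqref{eq:mixing} gives
\[
f_S(g)=O\big(\|b\|^n\varepsilon+\|b\|^{n\kappa}\varepsilon^{-A}e^{-\kappa|t|/n}\big).
\]
Take $\varepsilon=e^{-\delta|t|}$ with $\delta=\kappa/(n(A+1))$.
\end{proof}

\subsection{Proof of theorem \ref{thm:RBS}}

We first set up a complex to which lemma~\ref{lem:strata} applies. A point of $R_S$ lies in a stratum $S'\supset S$. The operator $c_S$ acts on forms on its basic neighbourhoods and preserves the growth condition. It commutes with $P_S(\Z)\supset P_{S'}(\Z)$, so it does not depend on the lift of the point to $Z_{S'}$. Thus $c_S$ is an idempotent endomorphism of the complex of sheaves $\mathsf L|_{R_S}$, and it fixes $\R_\chi$. Its image $\mathsf L_S$ is a direct summand, hence again a soft resolution of $\R_\chi|_{R_S}$. We use these resolutions, with transition maps $c_{S'}$.

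Represent a class in the kernel of $\av$ by a closed special form $\omega$. The functions \eqref{eq:coeff} have mean zero. So do their left-invariant derivatives, by invariance of the measure. Hence lemma~\ref{lem:equi} applies to all of them. The coframe elements which occur in $c_S\omega$ are invariant under $\varphi_t$. The frame fields are either invariant under $\varphi_t$, or tangent to the $N_S$-orbits, in which case they annihilate the coefficients. Therefore, for each $k$ there are $c,\delta>0$ with
\begin{equation}\label{eq:decay}
\big|\varphi_t^*c_S\omega\big|_k(bb^\Tr)=O\big(\min\{1,\ \|b\|^ce^{-\delta|t|}\}\big),
\qquad t\in\R_{\geq0}^S .
\end{equation}
Put $\eta_\emptyset=\omega$, and for $S=\{a_1<\dots<a_s\}$ put
\[
\eta_S=(-1)^s\int_{\R_{\geq0}^S}\iota_{a_1}\cdots\iota_{a_s}\,\varphi_t^*c_S\omega\ \td t .
\]
Split this integral at $|t|=(c/\delta)\log\|b\|$. By \eqref{eq:decay}, $\eta_S$ is a smooth form on $\LP_n$, and
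\[
|\eta_S|_k(bb^\Tr)=O\big((1+\log\|b\|)^s\big)\qquad\text{for all }k.
\]
It is fixed by $c_S$ and transforms by $\chi$ under $P_S(\Z)$. On a basic neighbourhood for a stratum $S'\supset S$, we can move the $N_{S'}$-coordinate into a compact set by an element of $N_{S'}(\Z)$, and then $\log\|b\|=O(\ell)$. So $\eta_S$ defines a section of $\mathsf L_S$ over $R_S$.

The form $c_S\omega$ is closed, and the fields $\xi_a$ commute. Cartan's formula gives
\[
\td\,\iota_{a_1}\cdots\iota_{a_s}\varphi_t^*c_S\omega
=\sum_{k=1}^s(-1)^{k-1}\frac{\partial}{\partial t_{a_k}}\,
\iota_{a_1}\cdots\widehat{\iota_{a_k}}\cdots\iota_{a_s}\varphi_t^*c_S\omega .
\]
When we integrate, the terms at $t_{a_k}=\infty$ vanish by \eqref{eq:decay}. The terms at $t_{a_k}=0$ give
\[
\td\eta_S=\sum_{k=1}^s(-1)^{k-1}c_S\,\eta_{S\setminus a_k}.
\]
Thus the family $\big((-1)^{s(s-1)/2}\eta_S\big)_S$ is a cocycle for \eqref{eq:total}, with component $\omega$ at $S=\emptyset$. By lemma~\ref{lem:strata}, the class of $\omega$ comes from $H_c^\bullet(\LP_n/\Gamma;\R_\chi)$.\qed

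\section{Integrals over sharblies}\label{sec:sharbly}

In this section we express the product of $\HH_\chi$ in terms of admissible forms.

\subsection{The sharbly complex}

We use the linear dual of the complex in \cite[\S2]{AMP}. Let $\Sh_n^m$ be the space of real functions $f$ on tuples $v=(v_1,\dots,v_m)$ of non-zero vectors in $\Z^n$, subject to the following conditions: $f$ is alternating, even in each $v_i$, zero unless the $v_i$ span $\Q^n$, and $f(\gamma v)=\chi(\gamma)f(v)$ for $\gamma\in\Gamma$. Put $\Sh_0=\R$. The differential is
\[
(\delta f)(v)=\sum_i(-1)^if(v_1,\dots,\widehat{v_i},\dots,v_m).
\]
The product of $f'\in\Sh_a$ and $f''\in\Sh_{n-a}$ is
\begin{equation}\label{eq:product}
(f'f'')(v)=\sum_F\pm\,\chi(\gamma_F)\,f'(v')\,f''(v'').
\end{equation}
Here $F$ runs over the $a$-dimensional subspaces spanned by some of the $v_i$, and $\gamma_F\in\Gamma$ maps $F$ to $\Q^a$. The tuple $v'$ consists of the $\gamma_Fv_i$ in $\Q^a$, the tuple $v''$ consists of the other $\gamma_Fv_i$ modulo $\Q^a$, and the sign is that of the shuffle. The cohomology of $\Sh=\bigoplus_n\Sh_n$ is the algebra $\HH_\chi$. Its coproduct is dual to the direct sum of tuples. (The other Koszul convention for duals gives an isomorphic Hopf algebra, by a sign in each degree.)

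A spanning tuple defines a map
\[
Q_v\colon\R_{>0}^m\to\PP_n,\qquad x\mapsto\sum_ix_iv_iv_i^\Tr .
\]
The identification of $H^\bullet(\Sh)$ with compactly supported cohomology is the following well-known fact, see \cite{AGM} and \cite[\S4]{AMP}.

\begin{lemma}\label{lem:derham}
The map which sends $\alpha$ to $v\mapsto\int Q_v^*\alpha$ is a quasi-isomorphism from the compactly supported $\chi$-forms on $\PP_n$ to $\Sh_n$.
\end{lemma}

\begin{proof}
It is enough to treat a normal subgroup $\Gamma'$ of finite index, and then to take isotypic parts. Choose a torsion-free principal congruence subgroup which identifies no two rays of any perfect cone. An ordering of its orbits of rays gives an invariant subdivision of the perfect cone decomposition into simplicial cones, without new rays. The resulting simplicial complex is contained in the full simplex on the non-zero vectors up to sign.

Both complexes are contractible. In both, the simplices which do not span are covered by contractible subcomplexes indexed by the proper non-zero subspaces of $\Q^n$, with the same nerve. So the inclusion of relative chain complexes is a quasi-isomorphism of complexes of free $\Gamma'$-modules, and it remains one on invariant cochains. For the smaller complex, integration is the de Rham isomorphism of a decomposition of $\PP_n/\Gamma'$ into finitely many open cells.
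\end{proof}

\subsection{An algebra of forms}

Fix $\rho\in C_c^\infty(\R)$ of integral $1$, and put $\theta=\rho(\log\det X)\,\td\log\det X$. On a product $\PP_{n_1}\times\dots\times\PP_{n_r}$, let $\Theta_r=\theta_1\wedge\dots\wedge\theta_r$. Put $K_0=\R$ and
\[
K_n=\bigoplus_S\Theta_{|S|+1}\wedge\mathsf A(R_S),\qquad K=\bigoplus_nK_n,
\]
where $\mathsf A(R_S)$ denotes the admissible forms on $\prod_k\BS_{n_k}$. The external product of forms makes $K$ an associative algebra, with
\[
(\Theta_r\omega)(\Theta_{r'}\omega')=(-1)^{r'|\omega|}\,\Theta_{r+r'}(\omega\otimes\omega').
\]
For $\omega\in\mathsf A(R_S)$ and $r=|S|+1$, define
\begin{equation}\label{eq:D}
\DD(\Theta_r\omega)=(-1)^r\,\Theta_r\,\td\omega+\sum_{a\notin S}(-1)^{k(a)}\,\Theta_{r+1}\res_{S\cup a}\omega,
\end{equation}
where $k(a)$ is the number of the block which $a$ splits. These two formulas show that $\DD$ is a derivation. Up to a shift and an overall sign, $K_n$ is the complex of lemma~\ref{lem:strata} for admissible forms. Forms which vanish near the boundary give a soft resolution of $j_!\R_\chi$ inside the one used there. Hence
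\begin{equation}\label{eq:Kc}
\theta\wedge\{\text{compactly supported $\chi$-forms on }\LP_n\}\ \subset\ K_n
\end{equation}
is a quasi-isomorphism.

Let $v$ be a spanning tuple. Let $F$ be a flag $0=F_0\subset\dots\subset F_r=\Q^n$ of type $S$, each of whose members is spanned by some of the $v_i$. Choose $\gamma_F\in\Gamma$ which maps it to the standard flag. The \emph{$k$-th block} of $v$ consists of the $\gamma_Fv_i$ with $v_i\in F_k\setminus F_{k-1}$, projected to $\Z^{n_k}$. The product of the maps $Q$ of the blocks is a map $Q_{v,F}\colon\R_{>0}^m\to\prod_k\PP_{n_k}$.

\begin{definition}
For $\omega\in\mathsf A(R_S)$, set
\begin{equation}\label{eq:I}
\II(\Theta_r\omega)(v)=\sum_F\chi(\gamma_F)\int_{\R_{>0}^m}Q_{v,F}^*(\Theta_r\wedge\omega),
\end{equation}
where $\R_{>0}^m$ has its standard orientation.
\end{definition}

The summands do not depend on the choice of $\gamma_F$. Integrating out $\Theta_r$ leaves the integral of $\omega$ over a product of simplices $\sigma_{m_k}=\R_{>0}^{m_k}/\R_{>0}$, one for each block.

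\subsection{Convergence}

Let $\widetilde\sigma_m$ be the permutohedral compactification of $\sigma_m$ in the variables $\sqrt{x_i}$. It is a compact manifold with corners, with one chart $[0,\infty)^{m-1}$ for each ordering of the indices. For the natural ordering, the coordinates are $\lambda_i=\sqrt{x_{i+1}/x_i}$. There is one facet $\widetilde\sigma_A\times\widetilde\sigma_{A^c}$ for each proper non-empty subset $A$ of the indices. It is reached by multiplying the $x_i$ with $i\notin A$ by $\lambda^2$ and letting $\lambda$ tend to zero.

\begin{lemma}\label{lem:extend}
For a spanning tuple $v$, the map $Q_v$ extends to a smooth map $\widetilde\sigma_m\to\BS_n$. On the interior of the facet $A$ it is given as follows.
\begin{enumerate}
\item If $v_A$ spans $\Q^n$, it equals $Q_{v_A}$.
\item If $v_A$ spans $\Q^a$ with $a<n$, it takes values in $e_{\{a\}}$. Its projection to $\LP_a\times\LP_{n-a}$ is $(Q_{v_A},Q_{\bar v_{A^c}})$, where the bar denotes reduction modulo $\Q^a$.
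\end{enumerate}
\end{lemma}

\begin{proof}
Work in the chart of the natural ordering. Let $i_j$ be the first index for which $v_1,\dots,v_{i_j}$ span a space of dimension $j$. After applying an element of $\Gamma$, this space is $\Q^j$ for every $j$. For $X=Q_v(x)$ and $i<j$, the coordinates of \S\ref{sec:coords} are given by minors:
\[
\Delta_j:=\det X_{\{j,\dots,n\},\{j,\dots,n\}}=d_j\cdots d_n,\qquad
U_{ij}\,\Delta_j=\det X_{\{i,j+1,\dots,n\},\{j,\dots,n\}} .
\]
By the Cauchy--Binet formula, both minors are linear combinations of monomials $\prod_{l\in A}x_l$, where $v_A$ is a basis modulo $\Q^{j-1}$. The $k$-th smallest element of such a set $A$ is at least $i_{j+k-1}$. So both minors are equal to $x_{i_j}\cdots x_{i_n}$ times a polynomial in the $\lambda_l$. For $\Delta_j$, this polynomial has non-negative coefficients and a positive constant term. It follows that $U_{ij}$ is smooth on the chart, and that $y_j$ is the product of $\lambda_{i_j}\cdots\lambda_{i_{j+1}-1}$ and a smooth positive function. This gives the extension.

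Statement (i) is clear. In (ii), the last $n-a$ rows of $X$ are $\lambda^2$ times a matrix which does not depend on $\lambda$. So in \eqref{eq:split}, the coordinate $u$ is independent of $\lambda$, while $X_2=\lambda^2Q_{\bar v_{A^c}}$ and $X_1=Q_{v_A}+O(\lambda^2)$.
\end{proof}

In particular, each integral in \eqref{eq:I} is the integral of a smooth form over a compact manifold with corners.

\subsection{Stokes' relations}

\begin{thm}\label{thm:stokes}
The map $\II\colon K\to\Sh$ is a quasi-isomorphism of differential graded algebras.
\end{thm}

\begin{proof}
A flag which contains a subspace $F$ is the same as a flag in $F$ together with a flag in $\Q^n/F$. So Fubini's theorem shows that $\II$ is multiplicative. The shuffle sign in \eqref{eq:product} comes from reordering the coordinates of $\R_{>0}^m$.

Next fix $v$ and a flag of type $S$, and apply Stokes' theorem to $\omega\in\mathsf A(R_S)$ on $\prod_k\widetilde\sigma_{m_k}$. Let $s_k$ be the logarithm of the sum of the variables in the $k$-th block. A facet splits one block, say the $k$-th, into a subset $A$ and its complement $A^c$. Let $s'$ and $s''$ be the corresponding logarithms. The function $s'-s''$ increases towards the facet. So if $\varpi$ is the boundary orientation, the standard orientation of $\R_{>0}^m$ is
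\begin{equation}\label{eq:orient}
-\,\td s_1\wedge\dots\wedge\td s_{k-1}\wedge\td s'\wedge\td s_{k+1}\wedge\dots\wedge\td s_r\wedge\td s''\wedge\varpi .
\end{equation}

Suppose first that the vectors in $A$ span $F_k/F_{k-1}$. By lemma~\ref{lem:extend}~(i), the map on the facet does not depend on the factor $\widetilde\sigma_{A^c}$. So the integral vanishes unless $A^c$ is a single index $i$. In that case it is the term of $\II(\Theta_r\omega)(v_1,\dots,\widehat{v_i},\dots,v_m)$ for the same flag, multiplied by $(-1)^{r+i}$ according to \eqref{eq:orient}. Every term of $\delta\II(\Theta_r\omega)(v)$ arises exactly once in this way.

Suppose now that they span a proper subspace, so that lemma~\ref{lem:extend}~(ii) applies after a change of basis. If some vector of $A^c$ lies in this subspace, then $|A^c|\geq2$ and the projection to $Z_{S\cup a}$ does not depend on the variable of that vector. Since $\omega$ is admissible, the integral vanishes. Otherwise $A$ and $A^c$ are blocks of a refined flag, of type $S\cup a$. The integral is then the term of $\II(\Theta_{r+1}\res_{S\cup a}\omega)(v)$ for that flag, multiplied by $(-1)^{r-k+1}$. Again every term arises exactly once.

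Summing over all flags gives
\[
\II(\Theta_r\td\omega)=(-1)^r\,\delta\II(\Theta_r\omega)
+\sum_{a\notin S}(-1)^{r-k(a)+1}\,\II(\Theta_{r+1}\res_{S\cup a}\omega).
\]
By \eqref{eq:D}, this says that $\delta\II=\II\DD$. Finally, $\PP_n=\R_{>0}\times\LP_n$, so lemma~\ref{lem:derham} shows that $\II$ is a quasi-isomorphism on the subcomplex \eqref{eq:Kc}. Hence it is one on $K_n$.
\end{proof}

If $\omega$ has compact type, then it vanishes on block diagonal matrices by \eqref{eq:block}. So $\theta\omega$ is a cocycle, and $\II(\theta\omega)(v)=\int_{\sigma_m}Q_v^*\omega$. The class attached to $\omega$ in \cite{BrBord,BHP} also pairs with the cells of the perfect cone decomposition by integration of $\omega$. It is therefore the class of $\II(\theta\omega)$, up to the sign fixed by orientation conventions. This cocycle vanishes on direct sums of tuples of positive rank, which shows again that the class is primitive.

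\section{The structure of the Hopf algebra}

\subsection{The subalgebra of invariant forms}\label{sec:inv}

Let $C=\bigoplus_{n\geq1}C_n$. The subalgebra $K^{\mathrm{inv}}=T(\theta C)$ of $K$ is freely generated by the elements $x_{k,J}=\theta\omega_{k,J}$ with $k\geq\max\{1,w(J)\}$. By lemmas~\ref{lem:basis} and~\ref{lem:asy},
\begin{equation}\label{eq:cobar}
\DD x_{k,J}=\sum\pm\,x_{k',J'}\,x_{k'',J''},
\end{equation}
where the sum is over pairs of generators with $k=k'+k''$ and $J=J'\sqcup J''$. Thus $K^{\mathrm{inv}}$ is the cobar complex of the coalgebra $\R\oplus C$ with coproduct \eqref{eq:block}. We write $\epsilon=x_{1,\emptyset}$, and $x_J=x_{w(J),J}$ for $J\neq\emptyset$.

\begin{proposition}\label{prop:inv}
The cohomology algebra of $K^{\mathrm{inv}}$ is the graded tensor product $\bigwedge(\epsilon)\otimes T(V)$, where $V$ is spanned by the classes of the $x_J$.
\end{proposition}

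\begin{proof}
Call $k-w(J)$ the \emph{excess} of $x_{k,J}$, and extend it additively to words. Since $w(J)=\max\{w(J'),w(J'')\}$, a term of \eqref{eq:cobar} lowers the excess by $\min\{w(J'),w(J'')\}$. So the excess defines a filtration, which is finite in each rank. The associated graded differential keeps exactly the terms in which $J'$ or $J''$ is empty.

The associated graded complex is therefore the cobar complex of the coalgebra dual to
\[
\R[t]\otimes\Big(\R\oplus\bigoplus_{J\neq\emptyset}\R b_J\Big),
\qquad\text{with all products }b_Jb_{J'}=0\quad(J,J'\neq\emptyset).
\]
Here $t^{k-w(J)}b_J$ is dual to $\omega_{k,J}$, and $b_\emptyset=1$. The Ext algebra of $\R[t]$ is an exterior algebra on one generator, and that of the second factor is a tensor algebra. By the K\"unneth formula, the words
\[
x_{J_1}\cdots x_{J_r}\qquad\text{and}\qquad\epsilon\,x_{J_1}\cdots x_{J_r}\qquad(r\geq0)
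\]
give a basis of the cohomology of the associated graded complex. These words are cocycles for $\DD$ itself. The inclusion of their span is a quasi-isomorphism on associated graded complexes, so they give a basis of $H^\bullet(K^{\mathrm{inv}})$.

It remains to find the relations. Since $w(J')\geq2$ for all $J'\neq\emptyset$, formulas \eqref{eq:block} and \eqref{eq:D} give
\[
\DD x_{2,\emptyset}=-\epsilon^2,\qquad \DD x_{w(J)+1,J}=-[\epsilon,x_J].\qedhere
\]
\end{proof}

\subsection{Proof of theorem \ref{thm:main}}

By theorem~\ref{thm:RBS}, we can choose a graded space $G_n$ of closed, compactly supported $\chi$-forms on $\LP_n$ which maps isomorphically onto the kernel of $\av$. Then
\begin{equation}\label{eq:CG}
C_n\oplus G_n\ \xrightarrow{\ \sim\ }\ H^\bullet(R_n;\R_\chi).
\end{equation}
Let $G=\bigoplus_nG_n$. Its elements vanish near the boundary, so $\DD(\theta G)=0$. Hence
\[
K'=T(\theta C\oplus\theta G)
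\]
is a differential graded subalgebra of $K$.

Filter $K'$ and $K$ by the number $r$ of blocks. On the associated graded complexes, and up to signs and shifts, the inclusion is the sum over $S$ of the maps
\[
\bigotimes_{k=1}^r(C_{n_k}\oplus G_{n_k})\longrightarrow\big(\mathsf A(R_S),\td\big),
\]
where the source has zero differential. These are quasi-isomorphisms by \eqref{eq:CG}, lemma~\ref{lem:poincare} and the K\"unneth formula. The filtration is finite in each rank, so $K'\subset K$ is a quasi-isomorphism. By theorem~\ref{thm:stokes}, $H^\bullet(K')\cong\HH_\chi$ as algebras.

As a complex,
\[
K'=\bigoplus_{j\geq0}K^{\mathrm{inv}}\otimes(\theta G\otimes K^{\mathrm{inv}})^{\otimes j}.
\]
So $H^\bullet(K')$ is the free product of $H^\bullet(K^{\mathrm{inv}})$ and $T(\theta G)$. With proposition~\ref{prop:inv}, this is the presentation in the theorem, with $\theta G$ in place of $E$.

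By the Milnor--Moore theorem \cite{MM}, $\HH_\chi$ is generated by primitive elements. We can therefore change each element of a homogeneous basis of $\theta G$ by a decomposable element so that it becomes primitive. Let $E$ be the span of the new elements. The map in the theorem is then surjective. In each bidegree its source and target have the same finite dimension, so it is bijective. It respects coproducts because the generators are primitive.\qed

\subsection{Proof of corollaries \ref{cor:lie} and \ref{cor:Ag}}

Let $E'$ be a copy of $E$, shifted by the bidegree of $\epsilon$, and put $Y=V\oplus E\oplus E'$. The odd derivation of $\mathbb L(Y)$ which maps $E$ identically to $E'$ and annihilates $V\oplus E'$ has square zero. It defines a semidirect product $\mathbb L(Y)\rtimes\R\epsilon$. This Lie algebra is generated by $\epsilon$, $V$ and $E$, subject only to $[\epsilon,\epsilon]=0$ and $[\epsilon,V]=0$. By theorem~\ref{thm:main}, its enveloping algebra is $\HH_\chi$, so it is the Lie algebra of primitive elements.

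The rank $\nu$ part of $\HH_\chi$ is spanned by $\epsilon$, since $\GL_1(\Z)$ and $\GL_2(\Z)$ are rationally acyclic. Hence the primitive elements of larger rank form $\mathbb L(Y)$. Over $\Q$, choose a bigraded complement of the commutators. Any such complement generates $\mathbb L(Y)$ freely after tensoring with $\R$, so it generates the rational form freely. This proves corollary~\ref{cor:lie}.

Now let $\chi=1$, and let $e\in\HH_1^\vee$ be dual to $\epsilon$. The Hopf algebra $\bigoplus_gW_0H_c^\bullet(\mathcal A_g)$ is defined in \cite[\S1.3]{BCGP} as the graded dual of $\HH_1^\vee/(e)$. The Hopf structure on $\HH_1^\vee$ used there agrees with that of \cite{AMP}, by Pal and Payne \cite{PP}. This dual is the subalgebra of $\HH_1$ which annihilates the ideal $(e)$. It contains every primitive element of rank greater than one, hence it contains $T(Y)$. Since $\HH_1^\vee$ is free over $\bigwedge(e)$, both subalgebras have the same Poincar\'e series, namely that of $\HH_1$ divided by that of $\bigwedge(\epsilon)$. So they are equal, and freeness descends to $\Q$ as before. This proves corollary~\ref{cor:Ag}.\qed

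\section{Small ranks}\label{sec:small}

Only this section uses automorphic representations. For a prime $p$, let $T_p\omega$ be the average of the forms $\gamma^*\omega$, where $\gamma$ runs over the integer matrices of determinant $p$ modulo left multiplication by $\SL_n(\Z)$. This normalised Hecke operator acts on compactly supported $\chi$-forms.

\subsection{Hecke operators}

\begin{lemma}\label{lem:hecke}
Let $n\geq2$ and $j\geq1$. For $\omega\in G_n$, the class of $T_p^j\omega$ in $H^\bullet(R_n;\R_\chi)$ tends to zero as $p\to\infty$.
\end{lemma}

\begin{proof}
The operator $T_p$ does not increase $\sup|\cdot|_k$. Its norm on the functions of mean zero in $L^2(\SL_n(\Z)\backslash\SL_n(\R))$ tends to zero as $p\to\infty$ \cite{COU}. Applying this to the functions \eqref{eq:coeff} shows that $T_p^j\omega\to0$ in $L^2$. By the Arzel\`a--Ascoli theorem, the convergence is locally uniform with all derivatives. The function $\ell$ is proper on $\LP_n/\Gamma$. Hence $T_p^j\omega\to0$ in the Fr\'echet space $\mathcal Z$ of closed $\chi$-forms for which all seminorms $\sup\ell^{-1}|\cdot|_k$ are finite.

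It remains to show that the class map $\mathcal Z\to H^\bullet(\mathsf L(R_n))=H^\bullet(R_n;\R_\chi)$ is continuous. Let $\mathcal Z'$ be a complement of its kernel. It has finite dimension. Let $\mathcal F_M$ be the Fr\'echet space of $\chi$-forms $\eta$ with $\td\eta\in\mathcal Z$ and all $\sup\ell^{-M}|\eta|_k$ finite. Then $\mathcal Z$ is the union over $M$ of the images of the continuous maps
\[
\mathcal F_M\oplus\mathcal Z'\to\mathcal Z,\qquad(\eta,\zeta)\mapsto\td\eta+\zeta .
\]
By Baire's theorem and the open mapping theorem, one of these maps is surjective and open. Its composite with the class map factors through the projection to $\mathcal Z'$, so it is continuous. Hence the class map is continuous.
\end{proof}

The next lemma is the restriction on cuspidal supports mentioned in the introduction, compare \cite{GG}.

\begin{lemma}\label{lem:unipotent}
For $n\leq11$, the operator $T_p$ is unipotent on $H_c^\bullet(\LP_n/\Gamma;\R_\chi)$.
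\end{lemma}

\begin{proof}
By Poincar\'e duality, it suffices to show that every system of Hecke eigenvalues in $H^\bullet(\SL_n(\Z);\mathbb C)$ is that of the trivial representation. This cohomology is computed by automorphic forms \cite[Theorem~18]{Franke98}. So the system belongs to an automorphic representation of $\GL_n$ which is unramified at all primes and has infinitesimal character $\{\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2\}$. By \cite{Langlands}, this is a subquotient of a representation induced from cuspidal representations $\pi_1,\dots,\pi_r$. The $\pi_i$ are unramified, and their infinitesimal characters partition this set.

By the purity lemma \cite[Lemme~4.9]{Clozel}, each part is symmetric about its midpoint. So each $\pi_i$ is a twist of an algebraic cuspidal representation of $\mathsf{PGL}_{n_i}$ of level one and motivic weight at most $n-1\leq10$. The only such representation is the trivial representation of $\mathsf{PGL}_1$ \cite[Theorem~F]{CL}. Thus the $\pi_i$ are the characters $|\cdot|^{(n+1)/2-i}$ in some order, and the Satake parameters are those of the trivial representation.
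\end{proof}

\subsection{Proof of theorem \ref{thm:E}}

We have $G_1=0$ because $R_1$ is a point. Let $2\leq n\leq11$, let $\omega\in G_n$, and let $m$ be the dimension of $H_c^\bullet(\LP_n/\Gamma;\R_\chi)$. By lemma~\ref{lem:unipotent}, the form $(1-T_p)^m\omega$ has class zero in this group, hence also in $H^\bullet(R_n;\R_\chi)$. By lemma~\ref{lem:hecke}, the latter class tends to that of $\omega$ as $p\to\infty$. So $\omega=0$ by \eqref{eq:CG}, and $E_n=0$.

For a bigraded space $Y$, write $Y(q)=\sum(-1)^i\dim Y_n^i\,q^n$. Outside the lowest rank of $V$, adding or removing the factor $\beta^5$ pairs off basis elements of opposite parity. So $V(q)=q^3$ for $\chi=1$, and $V(q)=q^4$ for $\chi=\det$. The series of $\bigwedge(\epsilon)\otimes T(V)$ is therefore $(1-q^\nu)/(1-V(q))=1/\Phi_\chi$. Theorem~\ref{thm:main} gives
\[
\HH_\chi(q)=\frac1{\Phi_\chi-E(q)},
\]
and so $\HH_\chi(q)\equiv1/\Phi_\chi$ modulo $q^{12}$. By Horozov \cite{Horozov}, the homological Euler characteristic of $\GL_n(\Z)$ with coefficients in a finite-dimensional representation vanishes for $n>10$. Thus $\HH_\chi(q)$ is a polynomial of degree at most $10$. Since $\Phi_\chi$ divides $1-q^{12}$, we conclude that $\HH_\chi(q)=(1-q^{12})/\Phi_\chi$. Solving for $E(q)$ finishes the proof.\qed

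\begin{example}
For $\chi=\det$, the rank $10$ part of $\HH_\chi$ has the following basis: the eight classes $x_J$ with $\max J=4$, the four products $\epsilon x_J$ with $\max J=3$, and
\[
\epsilon x_{\{1\}}^2,\qquad x_{\{1\}}x_{\{2\}},\qquad x_{\{2\}}x_{\{1\}},\qquad
x_{\{1\}}x_{\{1,2\}},\qquad x_{\{1,2\}}x_{\{1\}} .
\]
As $\dim\PP_{10}=55$, the Poincar\'e polynomial of $\GL_{10}(\Z)$ is
\[
1+t^5+t^9+t^{13}+t^{14}+t^{16}+t^{18}+t^{21}+t^{22}+2t^{24}+t^{25}+t^{27}+2t^{29}+t^{30}+t^{32}.
\]
The coefficients equal to $2$ reflect the two brackets displayed in the introduction.
\end{example}

\begin{remark}
It is stated in \cite[\S1.6]{BCGP} that the Euler characteristic of $\bigwedge(\epsilon)\otimes T(V)$ departs from Horozov's values in rank $9$. Theorem~\ref{thm:E} says that they agree, and that $\GL_9(\Z)$ has homological Euler characteristic $-1$. A direct evaluation of Horozov's formula gives the same number. Two block diagonal matrices contribute, with blocks $\pm1$ of size two, $\mp1$ of size one, and one block of each of the orders $3$, $4$ and $6$. Each has resultant factor $3456$ and a centraliser of Euler characteristic $-\frac1{24}\cdot\frac12\cdot\frac16\cdot\frac14\cdot\frac16$, so each contributes $-\frac12$.
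\end{remark}

\end{document}
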